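\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theoint}{Theorem}
\renewcommand{\thetheoint}{\Alph{theoint}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Kl}{\mathsf{Kl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}

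\begin{document}
\title{The frontier of Kloosterman paths has dimension $4/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11L05, 11T23, 28A80, 60G17, 60J65}
\keywords{Kloosterman sums, random Fourier series, Brownian frontier, Hausdorff dimension}

\begin{abstract}
The polygons traced by the partial sums of normalized Kloosterman sums modulo $p^n$ converge in law to a random Fourier series with bounded independent coefficients, by work of Kowalski and Sawin for $n=1$ and of Ricotta, Royer and Shparlinski for higher powers. We prove that the outer boundary of the limiting curve has Hausdorff dimension $4/3$ almost surely. This is the value conjectured by Mandelbrot, and established by Lawler, Schramm and Werner, for planar Brownian motion. For every fixed $n\geq1$ and $A>0$, we also show that most Kloosterman paths modulo $p^n$ exhibit the exponent $4/3$ at all small scales down to $(\log p)^{-A}$.
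\end{abstract}
\maketitle

\section{Introduction and statement of the results}

\subsection{Background}
Fix an integer $n\geq1$ and write $q=p^n$, where $p$ is an odd prime. For integers $a$ and $b$ with $p\nmid b$, the normalized Kloosterman sum
\[
\Kl_q(a,b)=\frac1{\sqrt q}\sum_{\substack{1\leq x\leq q\\ p\nmid x}}e\Big(\frac{ax+b\overline x}{q}\Big),\qquad e(z)=\exp(2i\pi z),\quad x\overline x\equiv1\bmod q,
\]
lies in $[-2,2]$. The \emph{Kloosterman path} $\gamma_q(a,b)$ is the polygon that starts at $0$ and visits the partial sums of this sum in order.

Choose $a$ and $b$ uniformly in $(\Z/q\Z)^\times$ and let $p\to\infty$. Then the path converges in law in $C^0([0,1],\C)$ to
\begin{equation}\label{series}
\Kl(t)=tU_0+\sum_{h\neq0}\frac{e(ht)-1}{2i\pi h}U_h ,
\end{equation}
where the $U_h$ are independent with common law
\[
\mu_1=\frac{\sqrt{4-x^2}}{2\pi}\,dx\quad\text{if }n=1,\qquad \mu_n=\frac12\delta_0+\frac{dx}{2\pi\sqrt{4-x^2}}\quad\text{if }n\geq2
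\]
on $[-2,2]$. The case $n=1$ is due to E.~Kowalski and W.~Sawin \cite{KS1}, and the case $n\geq2$ to G.~Ricotta and E.~Royer \cite{RR}. With I.~Shparlinski, the last two authors showed that $b$ may be kept fixed if $n\geq31$ \cite{RRS}. D.~Mili\'cevi\'c and S.~Zhang \cite{MZ} treated fixed $p$ and growing $n$.

These theorems reduce the question of what a Kloosterman path looks like to the study of \eqref{series}. This function is almost surely H\"older continuous of every order below $1/2$ and nowhere differentiable \cite{KS1,RR}. For $n=1$, the support of its law is determined in \cite{KS2}, and small ball probabilities are estimated in \cite{Kys}. For dimensions of images and graphs of other Fourier series, see \cite{Kah,CH,LLZ}.

The most visible feature of a plane curve is its outline, or \emph{frontier}: the boundary of the unbounded component of its complement. For planar Brownian motion, B.~Mandelbrot \cite{Man} conjectured that the frontier has dimension $4/3$. This was proved by G.~Lawler, O.~Schramm and W.~Werner \cite{LSW1,LSW2}, building on \cite{Law}. We know of no earlier result on the dimension of the frontier of \eqref{series}.

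\subsection{Our results and approach}
In the first two theorems, $(U_h)_{h\in\Z}$ is any sequence of independent, uniformly bounded real random variables of mean $0$ and variance $1$. This includes all the laws $\mu_n$, as well as random signs. We always use the continuous version of \eqref{series}.

\begin{theoint}[Dimension of the frontier]\label{A}
Almost surely, the frontier of $\Kl([0,1])$ has Hausdorff dimension and box dimension $4/3$. More precisely, almost surely, for every connected component $\Omega$ of $\C\setminus\Kl([0,1])$ and every open set $W$ meeting $\partial\Omega$, both dimensions of $W\cap\partial\Omega$ equal $4/3$.
\end{theoint}

The curve itself is two-dimensional. In fact, R.~Kaufman's theorem \cite{Kau} on Brownian motion carries over.

\begin{theoint}[Dimension doubling]\label{B}
Almost surely, $\dim_H\Kl(F)=2\dim_HF$ for every $F\subset[0,1]$.
\end{theoint}

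The third theorem concerns the Kloosterman sums themselves. Write $\Fr(E)$ for the frontier of a compact set $E$, and $\cN(E,\rho)$ for the least number of discs of radius $\rho$ that cover $E$.

\begin{theoint}[Frontier of Kloosterman paths]\label{C}
Let $n\geq1$, $A>0$ and $\eps>0$. There is $\rho_*>0$ such that, for every large enough prime $p$, a proportion at least $1-\eps$ of the pairs $(a,b)$ of invertible classes modulo $p^n$ satisfy
\[
\rho^{-4/3+\eps}\leq\cN\big(\Fr(\gamma_{p^n}(a,b)),\rho\big)\leq\rho^{-4/3-\eps}\qquad\text{for all }\rho\in[(\log p)^{-A},\rho_*].
\]
\end{theoint}

The picture at scale $\rho$ involves about $\rho^{-2}$ complete Kloosterman sums. For large $A$, this is far more than can be jointly equidistributed in a family of size $p^{2n}$. We do not reach scales that are a negative power of $p$.

If the $U_h$ were Gaussian, \eqref{series} would be a Brownian motion on $[0,1/2]$. Theorem~\ref{A} cannot be read off from that case. The two laws are mutually singular. Moreover, however the two series are coupled, their difference is not H\"older continuous of any order above $1/2$, because a positive proportion of the Gaussian coefficients are large. The Markov property and conformal invariance, on which the Brownian proof rests, are not available either.

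Our argument has three steps. First, a Gaussian approximation theorem of A.~Zaitsev \cite{Zai} shows that a few short pieces of the path can be coupled with independent Brownian motions, with a very small probability of failure. So a property of Brownian motion that is very likely, and stable under perturbation, holds everywhere along the path.

Second, the upper bound follows from the Brownian disconnection exponent, once disconnection is shown to be stable.

Third, for the lower bound, we show that \emph{every} small disc that touches the curve from outside gives rise to many smaller such discs. This produces a Cantor set in the frontier. Working with a tree of regions in the complement is in the spirit of C.~Bishop, P.~Jones, R.~Pemantle and Y.~Peres \cite{BJPP}. The Brownian dimension theorem is not enough to count the small discs, since the dimension could be carried by narrow fjords that a perturbation would close. We exclude this by Werner's inversion invariance \cite{Wer} and a winding argument.

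All the estimates are uniform over the processes that satisfy the first step. Theorem~\ref{C} follows by checking that step, through moments, for a series whose first coefficients are Kloosterman sums.

\subsection{Organization of the paper}
Section~\ref{s2} collects facts about Brownian motion. The local coupling is built in Section~\ref{s3}. Sections~\ref{s4} and~\ref{s5} contain the upper and the lower bound, and Section~\ref{s6} the arithmetic input. The three theorems are deduced in Section~\ref{s7}.

\subsection{Notation}
The open disc of centre $z$ and radius $\rho$ is $D(z,\rho)$. For a compact set $E$, the unbounded component of $\C\setminus E$ is $\Omega(E)$, and $E$ \emph{surrounds} a set if that set lies in a bounded component.

Brownian motions are planar, have standard real and imaginary parts, and start at $0$ unless stated otherwise. For a path $Z$ and an interval $J=[t,t+\ell]$, we put
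\[
Z_J(u)=\ell^{-1/2}\big(Z(t+\ell u)-Z(t)\big),\qquad0\leq u\leq1.
\]
The letters $r$, $r'$, $r_0$ denote negative powers of $2$, and $\cD_r$ is the set of intervals $[jr,(j+1)r]\subset[0,1]$. In the proofs, $0<\eps<1/20$. The letter $c$ denotes positive constants. These and the implied constants may depend on $\eps$, $n$, $A$ and the bound for the $U_h$.

\section{Background on planar Brownian motion}\label{s2}

\subsection{Two theorems on the Brownian frontier}

\begin{proposition}[Disconnection exponent \cite{LSW1,LSW2}]\label{lsw}
Let $B^1,B^2$ be independent Brownian motions started uniformly on the unit circle and stopped on reaching the circle of radius $R$. The probability that their union does not disconnect the two circles is $R^{-2/3+o(1)}$ as $R\to\infty$. In particular, their union fails to surround $0$ with probability at most $R^{-2/3+o(1)}$.
\end{proposition}

Let $Y$ be a Brownian bridge of duration $1$ from $0$ to $0$. Let $\mathfrak m$ be the image of the measure $dz\,T^{-2}dT\,\P(dY)$, where $z\in\C$ and $T>0$, under $(z,T,Y)\mapsto\Fr(z+\sqrt T\,Y[0,1])$.

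\begin{proposition}[Inversion invariance \cite{Wer}]\label{werner}
The measure $\mathfrak m$ is carried by Jordan curves of Hausdorff dimension $4/3$, and it is invariant under $z\mapsto1/z$.
\end{proposition}

\subsection{Elementary facts}
We use Eilenberg's criterion: if $E$ is compact and $z\notin E$, then $z\in\Omega(E)$ if and only if $\arg(\cdot-z)$ has a continuous determination on $E$.

Consider a smooth curve that goes once around the origin and crosses itself transversally. Any curve uniformly close to it surrounds a fixed disc about $0$. In each dyadic annulus, a Brownian motion $B$ follows a scaled copy of such a curve with probability bounded below. This gives two standard facts.
\begin{itemize}
\item[(L1)] With probability $1-O((w/\ell)^c)$, some arc of $B$ traced before it leaves $D(0,\ell)$ surrounds $\overline D(0,w)$.
\item[(L2)] Almost surely, for each $t>0$ there are an arc of $B[0,t]$ and $w>0$ such that every curve uniformly within $w$ of this arc surrounds $\overline D(0,w)$.
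\end{itemize}

The next lemma is Kaufman's counting argument.

\begin{lemma}\label{count}
Let $\kappa>0$ and let $m$ be large. Outside an event of probability $\exp(-m^{\kappa/2})$, all the arcs $B[j/m,(j+1)/m]$, $0\leq j<m$, have diameter at most $m^{\kappa-1/2}/10$, and no disc of radius $3m^{\kappa-1/2}$ contains more than $m^{3\kappa}$ of their starting points.
\end{lemma}

\begin{proof}
The first assertion fails with probability $\ll m\exp(-cm^{2\kappa})$. Let $k=\lceil m^{2\kappa/3}\rceil$, and count the tuples $j_1<\dots<j_k$ for which consecutive points $B(j_i/m)$ are within $6m^{\kappa-1/2}$ of each other. Since $\P(|B(j/m)|\leq6m^{\kappa-1/2})\leq18m^{2\kappa}/j$, their expected number is at most $m(36m^{2\kappa}\log m)^k$. If the second assertion fails, there are at least $(m^{3\kappa}/k)^k$ of them. By Markov's inequality, this has probability at most $e^{-k}$.
\end{proof}

\section{On Zaitsev's estimate and locally Brownian paths}\label{s3}

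Since the $U_h$ are real, $\Kl(1-t)=U_0-\overline{\Kl(t)}$. We call a path $Z$ \emph{symmetric} if $Z(1-t)$ is the mirror image of $Z(t)$ in some vertical line, its \emph{axis}. Intervals $J_1,\dots,J_\nu\subset[0,1]$ are \emph{admissible} if the $2\nu$ intervals $J_i$, $1-J_i$ have disjoint interiors.

\begin{definition}\label{def}
Let $0<\theta\leq1/50$ and $\ell_0>0$. A random continuous path $Z\colon[0,1]\to\C$ is \emph{locally Brownian} with parameters $(\theta,\ell_0)$ if the following holds for all $\ell\leq\ell_0$. Given $\nu\leq\ell^{-\theta}$ admissible intervals $J_i$ of length at most $\ell$, one can couple $Z$ with independent Brownian motions $B_i$ so that
\[
\P\big(\max_i\|Z_{J_i}-B_i\|_\infty>\ell^\theta\big)\leq\exp(-\ell^{-\theta}).
\]
\end{definition}

A property of $Z$ depending on $r$ holds \emph{at all small scales} if the probability that it fails for some $r\leq r_0$ tends to $0$ with $r_0$, at a rate depending only on $\theta$, $\ell_0$ and $\eps$. It then holds almost surely for all small $r$.

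We use the following weak form of \cite[Theorem~1.1]{Zai}; see \cite[(1.1)]{BM} for its formulation as a coupling.

\begin{proposition}[Zaitsev's estimate]\label{zai}
Let $X$ be a finite sum of independent centred random vectors in $\R^d$, each of norm at most $\tau$. For any $\lambda>0$, one can couple $X$ with a centred Gaussian vector $G$ of the same covariance so that
\[
\P(|X-G|>\lambda)\ll d^3\exp\big(-c\lambda/(d^3\tau)\big),
\]
with absolute constants.
\end{proposition}

By taking weak limits of couplings, this extends to series that converge in $L^2$.

We also need a chaining bound. Let $X$ be a continuous process on an interval $[t,t+\ell]$, let $j\geq4$, and suppose that $\|X(s)-X(s')\|_{L^j}\ll\sqrt{j|s-s'|}$. The largest increment over the $2^i$ dyadic subintervals of generation $i$ has norm $\ll2^{i/j-i/2}\sqrt{j\ell}$. Summing over $i$ gives
\begin{equation}\label{chain}
\Big\|\sup_s|X(s)-X(t)|\Big\|_{L^j}\ll\sqrt{j\ell}.
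\end{equation}

\begin{corollary}\label{model}
The path $Z=\sqrt2\,\Kl$ is locally Brownian with $\theta=1/50$.
\end{corollary}

\begin{proof}
The increment of $Z$ over an interval $I$ is $\sqrt2\sum_hU_h\int_Ie(hx)\,dx$. Put $\widehat f(h)=\int_0^1f(x)e(hx)\,dx$. For real $f,g\in L^2$ supported in $\bigcup J_i$, Parseval's formula and admissibility give
\[
\sum_h\widehat f(h)\overline{\widehat g(h)}=\int fg,\qquad\sum_h\widehat f(h)\widehat g(h)=\int f(x)g(1-x)\,dx=0 .
\]
So the increments of $Z$ inside the $J_i$ have the same covariances as Brownian increments.

Cut $[0,1]$ into $m=\lceil\ell^{-4\theta}\rceil$ equal cells. The increments of all the $Z_{J_i}$ over the cells form a vector of real dimension $d=2\nu m\ll\ell^{-5\theta}$. The contribution of one $U_h$ to this vector has norm $\ll\sqrt{\nu m}\,\ell^{1/2}/m\leq\ell^{1/2}$. Apply Proposition~\ref{zai} with $\lambda=\ell^{4\theta}$, and complete the Gaussian vector to independent Brownian motions $B_i$ by inserting bridges. Outside an event of probability $\ll d^3\exp(-c\ell^{19\theta-1/2})$, we get $|Z_{J_i}-B_i|\leq\sqrt m\lambda\ll\ell^{2\theta}$ at the endpoints of the cells.

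By Hoeffding's inequality, \eqref{chain} applies to $Z_{J_i}$ on each cell for every $j\geq4$, and it also applies to $B_i$. Take for $j$ a small multiple of $\ell^{-2\theta}$. Outside an event of probability $\ll d\exp(-c\ell^{-2\theta})$, none of these paths moves by more than $\ell^\theta/3$ in a cell. This proves the corollary.
\end{proof}

\begin{corollary}\label{kauf}
Let $Z$ be locally Brownian. At all small scales, $\diam Z(I)\leq r^{1/2-\eps}$ for all $I\in\cD_r$, and each disc of radius $r^{1/2}$ meets $Z(I)$ for at most $r^{-\eps}$ intervals $I\in\cD_r$.
\end{corollary}

\begin{proof}
The first assertion follows from Definition~\ref{def} and a union bound.

Let $M(r)$ be the largest number of $I\in\cD_r$ whose images meet one disc of radius $r^{1/2}$. Given $r'$, let $r$ be maximal with $r^{1+\theta}\leq r'$, so that $m=r/r'$ lies in $[r^{-\theta}/4,r^{-\theta}]$. For each $I\in\cD_r$, couple $Z_I$ with a Brownian motion and apply Lemma~\ref{count} with $\kappa=\eps/6$. A union bound over $I$ shows that, at all small scales $r'$, any disc of radius $r'^{1/2}$ meets the images of at most $m^{\eps/2}$ of the $m$ subintervals of any $I\in\cD_r$. Thus $M(r')\leq(r/r')^{\eps/2}M(r)$. If this holds for all $r'\leq r_0$, iteration gives $M(r')\leq r'^{-\eps/2}/r_0$, which suffices.
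\end{proof}

\section{On the upper bound via the disconnection exponent}\label{s4}

We now show that most of the path is enclosed in small loops, even after a perturbation.

\begin{proposition}[Upper bound]\label{upper}
Let $Z$ be locally Brownian. At all small scales, there is a set $\cU\subset\cD_r$ of at most $r^{-2/3-4\eps}$ intervals with the following property. If $x\in I\in\cD_r\setminus\cU$ and $\widetilde Z$ is continuous with $\|\widetilde Z-Z\|_\infty\leq r^{1/2}$, then $\widetilde Z(x)$ is surrounded by a compact subset of $\widetilde Z[0,1]$ of diameter at most $3r^\eps$.
\end{proposition}

Say that a pair of curves \emph{$w$-surrounds} $0$ if the union of any pair of curves uniformly within $w$ of them surrounds $0$.

\begin{lemma}\label{stable}
In the setting of Proposition~\ref{lsw}, almost surely, if the union of $B^1$ and $B^2$ surrounds $0$, then the pair $w$-surrounds $0$ for some $w>0$.
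\end{lemma}

\begin{proof}
Let $L^1,L^2$ be continuous logarithms of $B^1,B^2$. Say that $(j,j',k)\in\{1,2\}^2\times\Z$ \emph{occurs} if the curves $L^j$ and $L^{j'}+2i\pi k$ meet. By Eilenberg's criterion, the union surrounds $0$ exactly when some $(j,j,k)$ with $k\neq0$ occurs, or $(1,2,k)$ occurs for two values of $k$. The same criterion applies to nearby curves, whose logarithms are close to $L^1,L^2$. So it is enough to show that such a triple, if it occurs, almost surely persists under small perturbations.

For $(1,2,k)$, condition on $B^1$ and let $\tau$ be the first time at which $L^2+2i\pi k$ hits $L^1$. Almost surely $\tau$ is not the final time, since $B^1$ and $B^2$ end at different points of the circle of radius $R$. By the strong Markov property and (L2), just after $\tau$ the curve $L^2+2i\pi k$ traces arbitrarily small arcs that surround the hitting point in a stable way. The curve $L^1$ passes through that point and is not constant. Hence any small perturbation of $L^1$ meets any small perturbation of one such arc.

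For $(j,j,k)$, apply the same argument to the parts of $L^j$ before and after a rational time. The final time is excluded because the circle of radius $R$ is not visited earlier.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{upper}]
By Proposition~\ref{lsw} and Lemma~\ref{stable}, we can fix $R$ and then $w$ so that $(B^1,B^2)$ fails to $w$-surround $0$ with probability at most $(2R)^{-2/3+\eps}/9$.

Let $\cU$ be the set of intervals without the stated property. Take $I=[t,t+r]\in\cD_r$ with $\dist(t,\{0,1/2,1\})\geq r^{1-5\eps}$; this omits $O(r^{-5\eps})$ intervals. Let $u$ be the largest power of $2$ not exceeding this distance or $r^\eps$. The points $t$ and $t\pm2^jr$ cut $[t-u,t+u]$ into $O(\log(1/r))$ admissible intervals. Apply Definition~\ref{def} to them with $\ell=r^\eps$, and concatenate. We obtain independent Brownian motions $B^+,B^-$ such that, with probability $1-O(r)$,
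\begin{equation}\label{arms}
Z(t\pm s)-Z(t)-B^\pm(s)\ll r^{\eps\theta}\max(r,s)^{1/2}\qquad(0\leq s\leq u).
\end{equation}

Put $R_j=r^{1/2-\eps}(2R)^j$, and let $k$ be maximal with $R_k\leq r^\eps u^{1/2}$. Let $T^\pm(y)$ be the time at which $|B^\pm|$ reaches $y$. With probability $1-O(r)$, we have $\diam Z(I)\leq r^{1/2-\eps/2}$ and $T^\pm(R_j)\leq r^{-\eps\theta}R_j^2\leq u$ for all $j\leq k$. Together with \eqref{arms}, this gives for small $r$
\[
|\widetilde Z(t\pm s)-\widetilde Z(x)-B^\pm(s)|\leq wR_j\qquad\big(0\leq j<k,\ s\leq T^\pm(R_{j+1})\big),
\]
for all $x\in I$ and all $\widetilde Z$ as in the statement. So $I\notin\cU$ as soon as, for some $j<k$, the two arcs $B^\pm[T^\pm(2R_j),T^\pm(R_{j+1})]$, divided by $2R_j$, $w$-surround $0$.

Given the past up to the times $T^\pm(R_j)$, the starting points of these arcs are independent. By the Poisson kernel formula, each has density at most $3$ with respect to the uniform measure. Therefore
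\[
\P(I\in\cU)\leq(2R)^{-(2/3-\eps)k}+O(r)\ll r^{1/3-2\eps}u^{-1/3}.
\]
Summing over $I$ gives $\E|\cU|\ll r^{-2/3-3\eps}$, and Markov's inequality concludes.
\end{proof}

Brownian motion is itself locally Brownian. So Proposition~\ref{upper} and Corollary~\ref{kauf} give, almost surely,
\begin{equation}\label{bmbox}
\cN(\Fr(B[0,1]),\rho)\leq\rho^{-4/3+o(1)}\qquad(\rho\to0).
\end{equation}

\section{On the lower bound via touching discs}\label{s5}

Write $\Gamma=Z[0,1]$. A \emph{$\rho$-point} is a point at distance exactly $\rho$ from $\Gamma$. Moving a $\rho$-point straight towards a nearest point of $\Gamma$ produces $\rho'$-points for all $\rho'<\rho$. The main result of this section is that $\rho$-points multiply at the rate $4/3$.

\begin{proposition}[Branching property]\label{branch}
Let $Z$ be symmetric and locally Brownian. For each small $\rho=r^{1/2}$ there is a deterministic $\rho'=r'^{1/2}\in[\rho^{1+\eps},\rho/4]$ such that the following holds at all small scales. For every $\rho$-point $z$ at distance more than $\rho^{1/2}$ from the axis, there are at least $(\rho/\rho')^{4/3-6\eps}$ $\rho'$-points at mutual distances at least $10\rho'$, each joined to $z$ by a curve in $D(z,3\rho)$ that stays at distance at least $\rho^2$ from $\Gamma$.
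\end{proposition}

We prepare the proof with four lemmas on Brownian motion. The first says that a given point is rarely cut off from infinity by a very narrow passage.

\begin{lemma}\label{neck}
Let $S\supset D(0,2\eta)$ be compact and convex, and put $E=S\cup B[0,1]$. Let $z\in\C$ and $0<100w\leq\ell\leq\eta$. The probability that $|B(1)|<\eta$, $\dist(z,E)\geq\ell$ and $z\in\Omega(E)$, while the closed $w$-neighbourhood of $E$ surrounds $z$, is $O((w/\ell)^c)$.
\end{lemma}

\begin{proof}
We may assume that $z\notin S$. Let $\mathcal X_t$ be the space obtained by attaching the segment $[0,t]$ to $S$ at $0$. Let $\phi\colon\mathcal X_t\to\C$ be the identity on $S$ and $B$ on the segment. As $\mathcal X_t$ is simply connected, $\arg(\phi-z)$ has a continuous determination $\vartheta$, which we choose consistently in $t$. Call $x,x'$ a \emph{winding pair} if
\[
|\phi(x)-\phi(x')|\leq2w\quad\text{and}\quad|\vartheta(x)-\vartheta(x')|\geq\pi .
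\]
There is none in $S$, by convexity. Let $\tau$ be the first $t$ such that $\mathcal X_t$ contains one. This is a stopping time, and the pair has the form $x,\tau$.

Suppose that the event of the lemma holds. Then $\tau\leq1$. Otherwise the number $\vartheta(x)+\operatorname{Arg}\frac{y-z}{\phi(x)-z}$ would be the same for all $x\in\mathcal X_1$ with $|\phi(x)-y|\leq w$. It would define a continuous argument of $y-z$ on the $w$-neighbourhood of $E$, against Eilenberg's criterion.

Let $\tau'$ be the first exit time after $\tau$ from $D=D(B(\tau),\ell/10)$. Then $\phi(\mathcal X_{\tau'})\subset E$, since if $\tau'>1$ the arc $B[1,\tau']$ stays within $\ell/5$ of $B(1)$, hence in $S$. As $z\in\Omega(E)$, it follows that $\vartheta$ takes equal values at points of $\mathcal X_{\tau'}$ with equal images.

Assume that an arc of $B[\tau,\tau']$ surrounds $\overline D(B(\tau),2w)$. The argument of $y-z$ varies by less than $1/4$ on $\overline D$. So the image of a path from $x$ to $\tau$ in $\mathcal X_\tau$ must leave $\overline D$, and it meets the arc before doing so. This gives two points with the same image at which $\vartheta$ differs by at least $\pi-1/2$, a contradiction. Hence there is no such arc. By (L1) and the strong Markov property, this has probability $O((w/\ell)^c)$.
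\end{proof}

\begin{lemma}\label{arc}
There are constants $\eta,c_1\in(0,1)$, $L\geq4$ and $\alpha\geq2$, depending on $\eps$, with the following property. Put $\cH=\{\im z\leq2\eta\}$. For all small $\delta$, with probability at least $c_1$, we have $|B(1)|<\eta$ and $B[0,1]\subset D(0,L-1)$, and there are at least $\delta^{-4/3+\eps}$ points, at mutual distances at least $10\delta$, each of which
\begin{itemize}
\item is within $\delta$ of $B[0,1]$ and at distance at least $\delta^{1+\eps}$ from $B[0,1]\cup\cH$;
\item is joined to $iL$ by a curve in $\overline D(0,L)$ at distance at least $\delta^\alpha$ from $B[0,1]\cup\cH$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: area outside a loop.} For a Jordan curve $J$, let $a^+_\delta(J)$ and $a^-_\delta(J)$ be the areas of the exterior and interior parts of its $\delta$-neighbourhood. Let $\mathcal A$ be the set of Jordan curves in $\{1/2<|z|<2\}$ that surround $0$. It is stable under inversion and has positive measure $\mathfrak m(\mathcal A)$. This measure is finite, because the loops concerned lie in $D(0,2)$ and have diameter at least $1$.

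By Proposition~\ref{werner}, almost every $J\in\mathcal A$ has area zero and lower box dimension at least $4/3$. So $a_\delta^+(J)+a_\delta^-(J)\geq\delta^{2/3+\eps/5}$ for small $\delta$. Inversion exchanges the two sides with bounded distortion, and $a_{5\delta}^+(1/J)\geq a_\delta^-(J)/20$. By invariance of $\mathfrak m$, the curves in $\mathcal A$ with $a^+_{5\delta}\geq\delta^{2/3+\eps/5}/40$ have measure at least $\mathfrak m(\mathcal A)/3$ for small $\delta$. Restricting $T$ to a fixed compact subset of $(0,\infty)$ loses at most $\mathfrak m(\mathcal A)/6$. By scaling, there is $c_2>0$ such that
\[
\P\big(a_\delta^+(\Fr(Y[0,1]))\geq\delta^{2/3+\eps/4}\big)\geq c_2\qquad\text{for all small }\delta.
\]

\emph{Step 2: adding a half-plane.} Almost surely, $Y$ has a unique lowest point $\zeta_-$ and a unique highest point $\zeta_+$. Put
\[
\cH_-=\{\im z\leq\im\zeta_-+4\eta\},\qquad\cH_+=\{\im z\geq\im\zeta_+-4\eta\}.
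\]
We claim that, if $\eta$ is small in terms of $Y$, every $z\in\Omega(Y[0,1])$ is joined to infinity in this domain by a curve that avoids $\cH_-$ or avoids $\cH_+$.

By the Schoenflies theorem, a homeomorphism of the plane maps the frontier of $Y$ to a circle. Pulling back radial rays, we find neighbourhoods $W_\pm$ of $\zeta_\pm$ such that every $z$ is joined to infinity by a curve missing one of them. For small $\eta$, the sets $\cH_\pm$ are disjoint and meet the convex hull of $Y$ only inside $W_\pm$. Follow the curve until just after it first leaves the convex hull, and then follow a horizontal half-line that misses the hull. If $z$ is outside the hull, use the half-line at once. This proves the claim.

Fix $\eta$ so that the claim holds with probability at least $1-c_2/2$. Let $\mathcal F$ be the event that the points within $\delta$ of $Y$ that are joined to infinity off $Y[0,1]\cup\cH_-$ have area at least $\delta^{2/3+\eps/4}/2$. By reflection symmetry, $\P(\mathcal F)\geq c_2/4$. The event $\mathcal F$ and the law of $Y$ are invariant under the cyclic shifts $Y\mapsto Y(u+\cdot)-Y(u)$. Hence
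\[
\P(\mathcal F,\ \im\zeta_-\geq-\eta)=\E\Big(\mathbf 1_{\mathcal F}\int_0^1\mathbf 1_{\im Y(u)\leq\im\zeta_-+\eta}\,du\Big)\geq c_3>0,
\]
because the integral is almost surely positive and does not depend on $\delta$. On this event, $\cH_-$ contains $\{\im z\leq3\eta\}$.

Choose $t_0\in(1/2,1)$ and $L\geq4$ so that, with probability at least $1-c_3/2$, we have $|Y|<\eta/2$ on $[t_0,1]$ and $|Y|<L/2$ on $[0,1]$. The law of $u\mapsto t_0^{-1/2}Y(t_0u)$ has bounded density with respect to Wiener measure. Put $S=\cH\cap\overline D(0,2L)$ and apply the above with $\delta/2$. With probability at least $c_4>0$, we get $|B(1)|<\eta$ and $B[0,1]\subset D(0,L-1)$, and the set
\[
G=\{z\in\Omega(S\cup B[0,1]):\dist(z,B[0,1])\leq\delta\}
\]
has area at least $\delta^{2/3+\eps/3}$.

\emph{Step 3: discarding bad points.} Put $\ell=\delta^{1+\eps}$. A point of $G$ within $\ell$ of $B[0,1]$ is within $\ell$ of its frontier. By \eqref{bmbox}, such points have area at most $\delta^{2/3+\eps/2}$ with probability $1-o(1)$. The points of $G$ within $\ell$ of $\cH$ have area $O(\delta)$. Among the other points, discard those surrounded by the closed $\delta^\alpha$-neighbourhood of $S\cup B[0,1]$. By Lemma~\ref{neck}, on the event of Step~2 their expected area is $O(\delta)$ if $\alpha$ is large.

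With probability at least $c_4/2$, half of the area of $G$ therefore remains. A maximal $10\delta$-separated subset of what remains has at least $\delta^{-4/3+\eps}$ points. From each of them, follow a curve to infinity off the $\delta^\alpha$-neighbourhood until it reaches the circle $|z|=L$, and then climb this circle to $iL$. In $\overline D(0,L)$ the distances to $S$ and to $\cH$ agree, so these curves are as required.
\end{proof}

From now on, $\alpha$ is the constant of Lemma~\ref{arc} and $\delta$ is small. A compact set $E$ is \emph{$\sigma$-rich} in a disc $D$ if there are at least $\delta^{-4/3+\eps}$ points $z$, at mutual distances at least $10\sigma\delta$, such that
\[
\sigma\delta^{1+\eps}\leq\dist(z,E)\leq\sigma\delta
\]
and each $z$ is joined to the centre of $D$ by a curve in $D$ at distance at least $\sigma\delta^\alpha$ from $E$. The \emph{chord} of an arc is the segment between its endpoints.

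In the next lemma, we make one copy of the arc of Lemma~\ref{arc} stick out beyond all competing arcs.

\begin{lemma}\label{site}
Let $N$ be a large integer and $\lambda\geq N^{1/5}$. Consider at most $N$ independent Brownian bridges of duration $1$, with fixed chords of length at most $N$. Let $y$ be at distance exactly $\lambda$ from the union of the chords. With probability at least $N^{-10^4}$, the union of the bridges is $(\sqrt3N)^{-1}$-rich in $D(y,2\lambda)$.
\end{lemma}

\begin{proof}
Multiply space by $\sqrt3N$ and time by $3N^2$, and put $\lambda'=\sqrt3N\lambda$. Cut each bridge into $N^2$ pieces of duration $3$. The increment over a piece is Gaussian, with mean of modulus at most $\sqrt3$ and variance at most $3$ in each coordinate.

Put $\Lambda=10\sqrt{\log N}$. There are at most $N^3$ pieces. So with probability at least $1/2$, all their increments have modulus at most $\Lambda$, and all their endpoints are within $\lambda'/10$ of their means, which lie on the chords. Condition on such endpoints. The pieces are then independent bridges.

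Let $X\colon[0,3]\to\C$ be a piece whose starting point is nearest to $y$. After a rigid motion, $X(0)=0$ and $y=id$ with $0.9\lambda'\leq d\leq1.2\lambda'$. With probability at least $1/2$, every other piece stays within $2\Lambda$ of its starting point, and so avoids $D(y,d-2\Lambda)$. Independently, we ask that
\begin{itemize}
\item $x=X(1)$ satisfies $|x-5i\Lambda|\leq1$;
\item the path $\omega(u)=X(1+u)-x$, $0\leq u\leq1$, has the properties in Lemma~\ref{arc};
\item the arcs $X[0,1]$ and $X[2,3]$ lie in $x+\cH$.
\end{itemize}
Let $g_t(z)=(2\pi t)^{-1}e^{-|z|^2/2t}$. With respect to the product of Lebesgue and Wiener measure, $(x,\omega)$ has density
\[
g_1(x)\,g_1(X(3)-x-\omega(1))/g_3(X(3)),
\]
which is $\gg e^{-50\Lambda^2}=N^{-5000}$ under the first two conditions. Given $(x,\omega)$, the two remaining arcs are independent bridges whose endpoints are at least $\eta$ below the boundary of $x+\cH$. By the reflection principle, each stays in $x+\cH$ with probability at least $1-e^{-2\eta^2}$. Altogether, our requirements are met with probability $\gg N^{-5000}$.

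Translate the points and curves of Lemma~\ref{arc} by $x$, and extend the curves by the segment from $x+iL$ to $y$. This segment is at distance at least $1$ from $X[0,3]$. For large $N$, all the curves lie in $\overline D(y,d-4\Lambda)$, so they are at distance at least $2\Lambda$ from the other pieces. The rescaled union is thus $1$-rich in $D(y,2\lambda')$.
\end{proof}

We now repeat this experiment at many independent places. Put
\[
\kappa=10^{-6},\quad m=\lceil\delta^{-\eps}\rceil,\quad N=\lceil m^{4\kappa}\rceil,\quad\lambda=m^{\kappa-1/2},\quad\sigma=\frac1{N\sqrt{3m}}\geq\delta^\eps.
\]
Say that a compact set \emph{touches the unit disc} if it avoids $D(0,1-\lambda)$ and, for some $\zeta$ with $|\zeta|=1$, it comes within $\lambda/2$ of every circle of centre $\zeta$ and radius at most $1/2$.

\begin{lemma}\label{many}
Let $\nu\leq m^{\kappa/4}$, let $x_1,\dots,x_\nu\in\C$, and let $B_1,\dots,B_\nu$ be independent Brownian motions. The probability that $E=\bigcup_i(x_i+B_i[0,1])$ touches the unit disc without being $\sigma$-rich in $D(0,2)$ is at most $\exp(-m^{\kappa/3})$.
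\end{lemma}

\begin{proof}
Cut each path into $m$ arcs of duration $1/m$, and let $\Pi$ be the union of their chords. Let $\mathcal G$ be the event that every $B_i$ satisfies the conclusion of Lemma~\ref{count}. It fails with probability at most $\nu\exp(-m^{\kappa/2})$. On $\mathcal G$, the sets $E$ and $\Pi$ are within Hausdorff distance $\lambda/10$.

If $\mathcal G$ holds and $E$ touches the unit disc, then the endpoints of the arcs have the following properties.
\begin{itemize}
\item[(a)] The chords have length at most $\lambda/10$, and any disc of radius $3\lambda$ contains at most $N$ starting points.
\item[(b)] There are $\lfloor1/(20\lambda)\rfloor$ points $y$, at mutual distances at least $10\lambda$ and at distance exactly $\lambda$ from $\Pi$, each joined to $0$ by a curve in $\overline D(0,3/2)$ at distance at least $\lambda$ from $\Pi$.
\end{itemize}
To see (b), let $s\leq1/2$ be a positive multiple of $10\lambda$. Go straight from $0$ to $(1-s)\zeta$; the distance to $\Pi$ stays at least $s-1.1\lambda>\lambda$. Then follow the circle $|z-\zeta|=s$ until this distance equals $\lambda$.

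Condition on endpoints satisfying (a) and (b), so that the arcs become independent bridges, and fix the points $y$. To each $y$, attach the arcs that start in $D(y,3\lambda)$. These families are disjoint, and each contains an arc whose chord is nearest to $y$. Apply Lemma~\ref{site} after scaling space by $\sqrt m$. Independently for each $y$, the attached arcs form a $\sigma$-rich set in $D(y,2\lambda)$ with probability at least $N^{-10^4}\geq m^{-1/20}$. So this happens for some $y$, outside an event of conditional probability $\exp(-m^{1/4})$.

If it does and $\mathcal G$ holds, the other arcs avoid $D(y,2.9\lambda)$, and the curve from $0$ to $y$ is at distance at least $0.9\lambda$ from $E$. Hence $E$ is $\sigma$-rich in $D(0,2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{branch}]
Take $\delta=r^{\eps\theta/(\alpha+2)}$. Then $8r^\theta\leq\sigma\delta^\alpha$ and $m\leq r^{-\theta}$ for small $r$. Choose $r'$ so that
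\[
\tfrac12\delta^{1+3\eps}<\rho'/\rho\leq\delta^{1+3\eps}.
\]
This gives $\rho^{1+\eps}\leq\rho'\leq\rho/4$ and $(\rho/\rho')^{4/3-6\eps}\leq\delta^{-4/3+\eps}$.

Fix $\nu\leq m^{\kappa/4}$ admissible intervals $I_i\in\cD_r$, and points $x_i\in r\Z[\sqrt{-1}]$ with $|x_i|\leq1/r$. By Definition~\ref{def} and Lemma~\ref{many}, the following holds outside an event of probability $2\exp(-m^{\kappa/3})$.
\begin{itemize}
\item[($*$)] Within Hausdorff distance $r^\theta$ of $\bigcup_i(x_i+Z_{I_i}[0,1])$, there is a compact set $E$ that is $\sigma$-rich in $D(0,2)$ or does not touch the unit disc.
\end{itemize}
There are at most $r^{-7m^{\kappa/4}}$ choices for the $I_i$ and $x_i$, and $m$ grows like a power of $1/r$. So at all small scales, ($*$) holds for all choices at once. We may also assume the conclusions of Corollary~\ref{kauf}, with an exponent as small as we wish. The rest of the argument is deterministic.

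Let $z$ be as in the statement, and let $I_i=[t_i,t_i+r]$ be all the intervals of $\cD_r$ whose images meet $D(z,3\rho)$. By Corollary~\ref{kauf}, there are at most $m^{\kappa/4}$ of them. In particular, $\Gamma\not\subset D(z,3\rho)$. They are admissible: otherwise some $Z(I_i)$ would meet both $D(z,3\rho)$ and its mirror image, whereas $\diam Z(I_i)\leq r^{1/3}$.

Use coordinates in which $z$ is the origin and $\rho$ is the unit of length. Apply ($*$) with $x_i$ a lattice point nearest to $(Z(t_i)-z)/\rho$. The set $E$ is within Hausdorff distance $2r^\theta$ of $\bigcup Z(I_i)$, which contains $\Gamma\cap D(0,3)$. Now $\Gamma$ is connected, avoids $D(0,1)$, meets the unit circle and leaves $D(0,3)$. Hence $E$ touches the unit disc, and so it is $\sigma$-rich in $D(0,2)$.

The resulting points are at distance between $\sigma\delta^{1+\eps}/2$ and $2\sigma\delta$ from $\Gamma$. Their curves are at distance at least $\sigma\delta^\alpha/2\geq\rho$ from $\Gamma$. Move each point straight towards a nearest point of $\Gamma$ until the distance is $\rho'/\rho$. The new points are at least $6\sigma\delta\geq10\rho'/\rho$ apart. Returning to the original coordinates gives the proposition.
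\end{proof}

\section{On Kloosterman paths via moments}\label{s6}

Let $a$ and $b$ be uniform in $(\Z/q\Z)^\times$, and put $V_h=\Kl_q(a-h,b)$. Let the $U_h$ have law $\mu_n$ and be independent of $(a,b)$. Parametrize $\gamma_q(a,b)$ by the function $F_p$ that vanishes at $0$, has derivative $\sqrt q\,e((ax+b\overline x)/q)$ on $|t-x/q|<1/(2q)$ when $p\nmid x$, and is locally constant elsewhere. Expanding the derivative in Fourier series gives
\begin{equation}\label{Fp}
F_p(t)=tV_0+\sum_{h\neq0}\frac{\sin(\pi h/q)}{\pi h/q}\cdot\frac{e(ht)-1}{2i\pi h}V_h .
\end{equation}
Put $H=\lceil(\log p)^{10A}\rceil$. Let $Z_p$ be the series $\sqrt2\,\Kl$ with $U_h$ replaced by $V_h$ for $|h|\leq H$. It is symmetric, since the $V_h$ are real.

\begin{proposition}[Approximation property]\label{hybrid}
For large $p$, the path $Z_p$ is locally Brownian with parameters independent of $p$, and $\E\|\sqrt2F_p-Z_p\|_\infty\ll H^{-1/4}$.
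\end{proposition}

We need the moment computations of \cite{KS1,RR}, uniformly in the number of factors. For prime moduli, such uniform versions are also used in \cite{ABL}.

\begin{lemma}\label{mom}
Let $k<p$ and $h_1,\dots,h_k\in\Z$. Suppose either that distinct $h_j$ are incongruent modulo $p$, or that one $h_j$ is incongruent to all the other terms. Then
\[
\E(V_{h_1}\cdots V_{h_k})=\E(U_{h_1}\cdots U_{h_k})+O(8^kp^{-1/2}).
\]
\end{lemma}

\begin{proof}
Let $n=1$ and fix $b$. Up to sign, $a\mapsto V_h$ is the trace function of a Kloosterman sheaf of rank $2$, tame at $h$ and of slope $1/2$ at infinity \cite{Kat}. For distinct classes $h$, the arithmetic and geometric monodromy groups of the direct sum are both a product of copies of $\mathrm{SL}_2$, one for each class \cite[Section~2]{KS1}. This gives the main term. The tensor product of our $k$ sheaves has rank $2^k$, at most $k+1$ singularities and slopes at most $1/2$, so its Euler characteristic is $O(k2^k)$. Deligne's theorem gives the error term.

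Let $n\geq2$. For $p\nmid a-h$, the classical evaluation \cite[Section~12.3]{IK} reads
\[
V_h=\sum_{y^2\equiv(a-h)b\bmod q}\epsilon_q\Big(\frac yq\Big)e\Big(\frac{2y}q\Big),\qquad\epsilon_q^2=\Big(\frac{-1}q\Big).
\]
Expand the product as a sum over $(y_1,\dots,y_k)$. Replacing $b$ by $b\beta^2$ and averaging over units $\beta$ removes all terms with $p\nmid\sum y_j$. Modulo $p$, we have $\sum y_j=\sum_gm_g\sqrt{(a-g)b}$, where $g$ runs over the classes of the $h_j$ and the integers $m_g\in[-k,k]$ record the signs chosen.

The functions $\sqrt{X-g}$ are linearly independent over $\mathbb F_p(X)$. So if some $m_g\neq0$, the norm of $\sum m_g\sqrt{X-g}$ is a non-zero polynomial of degree at most $2^k$. Outside $k+4^k$ classes of $a$ modulo $p$, only the terms with all $m_g=0$ therefore survive.

Under the second hypothesis there is no such term, and the main term is $0$ too. Under the first, each such term equals $1$. If $g$ has multiplicity $k_g$, their number is $\prod_g\binom{k_g}{k_g/2}$, read as $0$ if some $k_g$ is odd, provided all the $(a-g)b$ are squares. By Weil's bound, the last condition has probability $\prod_g\frac12+O(kp^{-1/2})$. As the $j$-th moment of $\mu_n$ is $\frac12\binom j{j/2}$ for $j\geq1$, the lemma follows.
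\end{proof}

\begin{proof}[Proof of Proposition~\ref{hybrid}]
\emph{The tail.} Let $T_K$ be the trigonometric polynomial formed by the terms of \eqref{Fp} with $K<|h|\leq2K$, without their constant parts. Consider the solutions of $h_1+h_2=h_3+h_4$ in this range. All but $O(K^2+K^3/p)$ of them satisfy the second hypothesis of Lemma~\ref{mom}. By Nikolskii's inequality,
\[
\E\|T_K\|_\infty^4\ll K\,\E\int_0^1|T_K|^4\ll K^{-1}+p^{-1/2}.
\]
For $K>q^2$, use instead the trivial bound $\|T_K\|_\infty\ll q/K$. Summing over $K=H,2H,4H,\dots$, the terms with $|h|>H$ have expected supremum $\ll H^{-1/4}+p^{-1/8}\log q\ll H^{-1/4}$. The same argument bounds the tail of \eqref{series}. Removing the sine factors for $|h|\leq H$ costs $O(H/q)$. This proves the second assertion.

\emph{The coupling.} Let $P_V$ and $P_U$ be the parts of $Z_p$ and $\sqrt2\,\Kl$ with $|h|\leq H$. Let $k$ be the largest even integer below $\sqrt{\log p}$. Choose $\theta\leq1/100$, depending only on $A$, so that $H^{8\theta}\leq k^{1/200}$ for large $p$. Take $\nu\leq\ell^{-\theta}$ admissible intervals $J_i$ of length at most $\ell$. By Corollary~\ref{model}, it suffices to couple $P_V$ and $P_U$ so that, for small $\ell$,
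\begin{equation}\label{goal}
\P\big(\max_i\|(P_V-P_U)_{J_i}\|_\infty>\ell^{2\theta}\big)\leq\exp(-\ell^{-2\theta}).
\end{equation}
Indeed, we can then add the same independent tail to both and glue the two couplings. If $\ell\leq H^{-4}$, the norms in \eqref{goal} are $\ll H\ell^{1/2}\leq\ell^{1/4}$ for any coupling. So assume that $\ell>H^{-4}$, whence $\ell^{-2\theta}\leq k^{1/200}$.

Let $c_h$, $|h|\leq H$, be real with $\sum c_h^2\leq1$. By Lemma~\ref{mom}, the moments of order $j\leq k$ of $\sum c_hV_h$ and $\sum c_hU_h$ differ by at most $p^{-1/3}$. In particular, both sums have $L^j$ norm $O(\sqrt j)$ for $j\leq k$. By Taylor's formula, their characteristic functions differ by $O(e^{-k})$ on $[-c\sqrt k,c\sqrt k]$.

Cut $[0,1]$ into $m=\lceil k^{1/10}\rceil$ equal cells. Let $X_V,X_U\in\R^d$ be the vectors of increments of the $(P_V)_{J_i}$ and of the $(P_U)_{J_i}$ over the cells, where $d=2\nu m\leq k^{1/8}$. By Bessel's inequality, $\xi\cdot X_V=\sum c_hV_h$ with $\sum c_h^2\leq|\xi|^2$, and likewise for $X_U$. So the characteristic functions of the two vectors differ by $O(e^{-k})$ for $|\xi|\leq c\sqrt k$.

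Add to each vector $k^{-1/4}$ times an independent standard Gaussian vector. By Fourier inversion, the two densities then differ uniformly by at most $k^de^{-c\sqrt k}$. Since $|X_V|$ and $|X_U|$ are at most $k^{O(1)}$, the total variation distance is at most $\exp(-k^{1/3})$. We can thus couple $P_V$ and $P_U$ so that $|X_V-X_U|\leq k^{-1/8}$ outside an event of probability $\exp(-k^{1/8})$. At the endpoints of the cells, this gives $|(P_V-P_U)_{J_i}|\leq\sqrt m\,k^{-1/8}\leq k^{-1/20}$.

Finally, apply \eqref{chain} with $j=k^{1/50}$. Outside an event of probability $d\exp(-k^{1/50})$, none of the paths $(P_V)_{J_i}$, $(P_U)_{J_i}$ moves by more than $k^{-1/50}$ in a cell. This proves \eqref{goal}.
\end{proof}

\section{Proof of Theorems \ref{A}, \ref{B} and \ref{C}}\label{s7}

For the first two theorems we work with $Z=\sqrt2\,\Kl$, which is symmetric, and locally Brownian by Corollary~\ref{model}.

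\begin{proof}[Proof of Theorem~\ref{B}]
By Corollary~\ref{kauf}, $Z$ is almost surely H\"older continuous of every order below $1/2$. So $\dim_HZ(F)\leq2\dim_HF$. By the same corollary, the preimage of any disc of small radius $r^{1/2}$ is covered by $r^{-\eps}$ intervals of length $r$. Hence $\dim_HF\leq\frac12\dim_HZ(F)+\eps$ for every $\eps$.
\end{proof}

The other two proofs use the following tree. Suppose that the conclusion of Proposition~\ref{branch} holds for all $r\leq r_0$, and put $\rho_0=r_0^{1/2}$. Let $z_0$ be a $\rho_0$-point at distance more than $5\rho_0^{1/2}$ from the axis. Put $\rho_{j+1}=\rho_j'$ and $\beta=4/3-6\eps$. Iterating the proposition gives a tree rooted at $z_0$, whose generation $j$ consists of $\rho_j$-points, each with at least $(\rho_j/\rho_{j+1})^\beta$ children. The closed discs of radius $4\rho_j$ about the points of generation $j$ are disjoint, and each lies in the disc of its parent. All points thus stay within $4\rho_0$ of $z_0$, so the condition on the axis is preserved.

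\begin{proof}[Proof of Theorem~\ref{A}]
Let $\Omega$ be a component of $\C\setminus\Gamma$. A compact subset of $\Gamma$ that surrounds a point of $\partial\Omega$ surrounds all of $\Omega$, so its diameter is at least $\diam\Omega$. By Proposition~\ref{upper} and Corollary~\ref{kauf}, for small $r$ the set $\partial\Omega$ is therefore covered by $r^{-2/3-4\eps}$ sets of diameter at most $r^{1/2-\eps}$. Letting $\eps\to0$ along a sequence, we find that almost surely every $\partial\Omega$ has upper box dimension at most $4/3$.

Let $W$ be an open set meeting $\partial\Omega$. Then $W\cap\partial\Omega$ is not contained in the axis. Otherwise $\Omega$ would contain an open half of a disc $D$ centred at a point of $\Gamma$ on the axis. By symmetry, $\Gamma\cap D$ would lie in the axis, contrary to Theorem~\ref{B}.

For small $r_0$, we can thus find a root $z_0\in\Omega$ as above with $\overline D(z_0,4\rho_0)\subset W$. All the points of the tree lie in $\Omega$, so its limit set lies in $W\cap\partial\Omega$. Put a probability measure on the limit set by dividing mass equally among children. A disc of generation $j$ has mass at most $(\rho_j/\rho_0)^\beta$. A set of diameter $s\in(\rho_{j+1},\rho_j]$ meets $O(1)$ of these discs, and $\rho_j\leq s^{1/(1+\eps)}$. By the mass distribution principle, $\dim_H(W\cap\partial\Omega)\geq\beta/(1+\eps)$. Let $\eps\to0$.
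\end{proof}

\begin{lemma}\label{robust}
Let $Z$ be symmetric and locally Brownian, and let $\eps'>0$. There is $\rho_*>0$, depending only on $\theta$, $\ell_0$ and $\eps'$, such that with probability at least $1-\eps'$,
\[
\rho^{-4/3+\eps'}\leq\cN\big(\Fr(\widetilde Z[0,1]),\rho\big)\leq\rho^{-4/3-\eps'}
\]
for all $\rho\leq\rho_*$ and all continuous $\widetilde Z$ with $\|\widetilde Z-Z\|_\infty<\rho^2$.
\end{lemma}

\begin{proof}
Take $\eps$ small in terms of $\eps'$, and then $r_0$ small. With probability at least $1-\eps'$, the conclusions of Corollary~\ref{kauf} and Propositions~\ref{upper} and~\ref{branch} hold for all $r\leq r_0$, and the horizontal width of $\Gamma$ exceeds $10\rho_0^{1/2}$. The last point follows from Definition~\ref{def}, applied to one short interval chosen before $r_0$.

For the upper bound, let $r$ be maximal with $3r^{1/2-\eps}\leq\rho$. Then $\rho^2\leq r^{1/2}$ for small $\rho$. The frontier of $\widetilde Z$ is covered by the sets $\widetilde Z(I)$, $I\in\cU$, and each of them lies in a disc of radius $\rho$.

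For the lower bound, root the tree at distance $\rho_0$ to the right of a rightmost point of $\Gamma$. Choose $j$ with $\rho_{j+1}<\rho\leq\rho_j$. The points of generation $j$ are joined to infinity by curves at distance at least $\rho^2$ from $\Gamma$. So they lie in $\Omega(\widetilde Z[0,1])$, within $2\rho_j$ of the frontier of $\widetilde Z$. They are more than $8\rho_j$ apart, so the covering number is at least
\[
(\rho_0/\rho_j)^\beta\geq\rho_0^\beta\,\rho^{-\beta/(1+\eps)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
By Proposition~\ref{hybrid}, Lemma~\ref{robust} applies to $Z_p$ with $\eps'=\eps/2$, uniformly for large $p$. By the same proposition and Markov's inequality, with probability $1-o(1)$ we have
\[
\|\sqrt2F_p-Z_p\|_\infty<(\log p)^{-2A}.
\]
Apply the lemma to $\widetilde Z=\sqrt2F_p$ at the scale $\sqrt2\rho$, and decrease $\rho_*$ to absorb the constants.
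\end{proof}

\begin{remark}
By Skorokhod's representation theorem, Lemma~\ref{robust} also applies to any family of paths that converges in law to \eqref{series}. The conclusion of Theorem~\ref{C} then holds with $(\log p)^{-A}$ replaced by some function tending to $0$. This covers the family with $b$ fixed and $n\geq31$ of \cite{RRS}, and the paths of Birch sums of \cite{KS1}.
\end{remark}

\begin{thebibliography}{BJPP97}

\bibitem[ABL21]{ABL} P.~Autissier, D.~Bonolis and Y.~Lamzouri, \emph{The distribution of the maximum of partial sums of Kloosterman sums and other trace functions}, Compos. Math. 157 (2021), 1610--1651.

\bibitem[BM06]{BM} P.~Berthet and D.~M. Mason, \emph{Revisiting two strong approximation results of Dudley and Philipp}, IMS Lecture Notes Monogr. Ser. 51 (2006), 155--172.

\bibitem[BJPP97]{BJPP} C.~J. Bishop, P.~W. Jones, R.~Pemantle and Y.~Peres, \emph{The dimension of the Brownian frontier is greater than 1}, J. Funct. Anal. 143 (1997), 309--336.

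\bibitem[CH22]{CH} E.~K. Chrontsios Garitsis and A.~J. Hildebrand, \emph{H\"older continuity and dimensions of fractal Fourier series}, arXiv:2208.09806.

\bibitem[IK04]{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[Kah85]{Kah} J.-P. Kahane, \emph{Some random series of functions}, 2nd ed., Cambridge Univ. Press, 1985.

\bibitem[Kat88]{Kat} N.~M. Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Princeton Univ. Press, 1988.

\bibitem[Kau69]{Kau} R.~Kaufman, \emph{Une propri\'et\'e m\'etrique du mouvement brownien}, C. R. Acad. Sci. Paris 268 (1969), 727--728.

\bibitem[KS16]{KS1} E.~Kowalski and W.~Sawin, \emph{Kloosterman paths and the shape of exponential sums}, Compos. Math. 152 (2016), 1489--1516.

\bibitem[KS17]{KS2} E.~Kowalski and W.~Sawin, \emph{On the support of the Kloosterman paths}, arXiv:1709.05192.

\bibitem[Kys26]{Kys} D.~Kyselov, \emph{Space-filling curves and small-ball probabilities for the Kloosterman process}, arXiv:2610.22645.

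\bibitem[LLZ26]{LLZ} C.-K. Lai, K.-S. Lau and P.-F. Zhang, \emph{Hausdorff dimension of images and graphs of some random complex series}, arXiv:2603.05986.

\bibitem[Law96]{Law} G.~F. Lawler, \emph{The dimension of the frontier of planar Brownian motion}, Electron. Comm. Probab. 1 (1996), 29--47.

\bibitem[LSW01]{LSW1} G.~F. Lawler, O.~Schramm and W.~Werner, \emph{The dimension of the planar Brownian frontier is $4/3$}, Math. Res. Lett. 8 (2001), 401--411.

\bibitem[LSW02]{LSW2} G.~F. Lawler, O.~Schramm and W.~Werner, \emph{Analyticity of intersection exponents for planar Brownian motion}, Acta Math. 189 (2002), 179--201.

\bibitem[Man82]{Man} B.~B. Mandelbrot, \emph{The fractal geometry of nature}, Freeman, 1982.

\bibitem[MZ23]{MZ} D.~Mili\'cevi\'c and S.~Zhang, \emph{Distribution of Kloosterman paths to high prime power moduli}, Trans. Amer. Math. Soc. Ser. B 10 (2023), 636--669.

\bibitem[RR18]{RR} G.~Ricotta and E.~Royer, \emph{Kloosterman paths of prime powers moduli}, Comment. Math. Helv. 93 (2018), 493--532.

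\bibitem[RRS20]{RRS} G.~Ricotta, E.~Royer and I.~Shparlinski, \emph{Kloosterman paths of prime powers moduli, II}, Bull. Soc. Math. France 148 (2020), 173--188.

\bibitem[Wer08]{Wer} W.~Werner, \emph{The conformally invariant measure on self-avoiding loops}, J. Amer. Math. Soc. 21 (2008), 137--169.

\bibitem[Zai87]{Zai} A.~Yu. Zaitsev, \emph{On the Gaussian approximation of convolutions under multidimensional analogues of S.~N. Bernstein's inequality conditions}, Probab. Theory Related Fields 74 (1987), 535--566.

\end{thebibliography}
\end{document}
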